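# Szegő Limit Theorems on Convex Bodies

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove both Szegő limit theorems, the first in its quotient form and the strong one, for the moment determinants of a continuous positive weight on an arbitrary convex body in $\mathbb R^d$. The constant in the strong theorem is an average of Szegő's constants over the maximal ellipses inscribed in the body. Both results come from an asymptotic diagonalization of the three-term recurrence of the orthogonal polynomials. For every Bernstein–Markov measure, the same limits hold outside a set of degrees of density zero. A central limit theorem for the associated determinantal processes follows.

## 1. Introduction

Let $\mathbb T$ be the unit circle, and write $\widehat f(k)$ for the Fourier coefficients of a function $f$ on $\mathbb T$. The Toeplitz determinants of a weight $w$ are $T_n(w):=\det[\widehat w(k-j)]_{0\le j,k\le n}$. Their growth is described by two theorems of Szegő; see Grenander and Szegő (1958).

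**Theorem 1.1 (Szegő Limit Theorems).** *If $f$ is a smooth real function on $\mathbb T$, then*
$$
\lim_{n\to\infty}\log\frac{T_n(e^f)}{T_{n-1}(e^f)}=\widehat f(0),
\qquad
\log T_n(e^f)=(n+1)\widehat f(0)+\sum_{k\ge1}k|\widehat f(k)|^2+o(1).
$$

Both formulas have analogues on the torus $\mathbb T^d$. For the first, this is due to Helson and Lowdenslager (1958). Lyons (2003) extended their theorem to quotients with additional rows and columns, by viewing such quotients as Gram determinants of projections. For the second, see Widom (1960) and Linnik (1975).

The formulas also have analogues for moment determinants on an interval; see Hirschman (1966), Johansson (1998), and Breuer and Duits (2017). Our subject is the version of these in several variables. For a measure $\mu$ on a compact set $K\subset\mathbb R^d$, define
$$
D_n(\mu):=\det\Big[\int x^{\alpha+\beta}\,d\mu(x)\Big]_{|\alpha|,|\beta|\le n}.
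$$
This matrix has size $N_n\sim n^d/d!$. It has $r_n\sim n^{d-1}/(d-1)!$ more rows than its predecessor. Under mild conditions, a theorem of Berman, Boucksom and Witt Nyström (2011) gives
$$
\log\frac{D_n(e^f\mu)}{D_n(\mu)}=N_n\int f\,d\mu_K+o(n^d),
$$
where $\mu_K$ is the equilibrium measure of $K$.

The analogues of Theorem 1.1 lie at the next order, $n^{d-1}$. An upper bound of that order for the quadratic term follows from Berman and Ortega-Cerdà (2018). Limits were found by Bardenet and Hardy (2020) for product measures on a cube, with another ordering of the monomials, and by Guillemin and Okikiolu (1997) for spheres and other Zoll manifolds. In those cases the orthogonal functions either factor or are eigenfunctions of an elliptic operator. We know of no earlier result for, say, Lebesgue measure on a pentagon. The local limits studied by Kroó and Lubinsky (2013) and Huang (2026) concern the leading order of the reproducing kernel, and so answer a different question.

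We treat every convex body $K$, with no smoothness, curvature or symmetry assumption. The strong theorem takes the form
$$
\log\frac{D_n(e^f\mu)}{D_n(\mu)}=\operatorname{tr}(P_nf)+\frac{r_n}2\int\sum_{k\ge1}k|\widehat{f_c}(k)|^2\,d\nu(c)+o(r_n).
$$
Here $P_n$ is the projection onto polynomials of degree at most $n$, and $f_c$ is the restriction of $f$ to the largest inscribed ellipse of shape $c$. The measure $\nu$ is an explicit probability measure on shapes. These ellipses are known from the work of Burns, Levenberg and Ma'u (2009) and Burns, Levenberg, Ma'u and Révész (2010) on the extremal function of $K$.

Like Lyons, we work with projections in Hilbert space. Our substitute for spectral factorization is a triangular form for multiplication by the coordinates, obtained by evaluating leading terms of polynomials at Fekete points. The diagonal entries describe ellipses that lie in $K$. An integration by parts shows that these ellipses are almost as large as possible, and this forces the off-diagonal entries to be negligible. Thus the recurrence of the orthogonal polynomials splits into about $r_n$ scalar recurrences with constant coefficients.

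Section 2 collects notation and the facts that we quote. The results are stated in Section 3, where the limit theorems are deduced from the theorem on recurrences. Section 4 treats inscribed ellipses, Section 5 estimates $D_n/D_{n-1}$, and Section 6 proves the theorem on recurrences. One lemma on Fekete points is proved in an appendix.

## 2. General Notation and Pluripotential Theory

Fix $d\ge2$. Let $\mathcal P_k$ be the complex polynomials in $d$ variables of degree at most $k$, and $\mathcal H_k$ the homogeneous ones of degree $k$. Their dimensions are $N_k$ and $r_k$. For $p\in\mathcal P_k$, let $\widetilde p\in\mathcal H_k$ be its part of degree $k$.

A **ball** is the closed unit ball $B$ of a complex norm on $\mathbb C^d$. Write $|h|_B:=\max_B|h|$, and let $B^*$ be the set of linear forms $\ell$ with $|\ell|_B\le1$. We represent points of the projective space $\mathbb P^{d-1}$ by points of $\partial B$. Let $\nu_B$ be the Monge–Ampère measure $(dd^c\log\|\cdot\|)^{d-1}$ on $\mathbb P^{d-1}$, where $\|\cdot\|$ is the norm of $B$. All Monge–Ampère measures are normalized to have mass 1.

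If $B$ is smooth and strongly convex, Leray's formula (Range (1986), Chapter IV) says that $h(x)=\int h(c)(1-\ell_c(x))^{-d}\,d\tau(c)$ for polynomials $h$ and interior points $x$. Here $\tau$ is a probability measure on $\partial B$ and $\ell_c\in B^*$. Expand in powers of $\ell_c(x)$ and approximate a general ball by such balls. This gives, in every dimension,
$$
\text{each }h\in\mathcal H_k\text{ lies in the absolutely convex hull of }\{r_k|h|_B\,\ell^k:\ell\in B^*\}.\tag{2.1}
$$

Let $\Delta_k$ be the maximum of $|\det[z_i^\alpha]_{i\le r_k,\,|\alpha|=k}|$ over $z_1,\dots,z_{r_k}\in\partial B$. For each $k$, fix a maximizing sequence, the **Fekete points** of degree $k$. By Cramer's rule, their Lagrange polynomials $h_i\in\mathcal H_k$ satisfy $|h_i|_B=1$. The limit
$$
\gamma_B:=\lim_{k\to\infty}N_k^{-1}\log\Delta_k\tag{2.2}
$$
exists and is finite (Zaharjuta (1975); Berman and Boucksom (2010), Corollary A). The empirical measures of the Fekete points tend weakly to $\nu_B$ on $\mathbb P^{d-1}$ (Berman, Boucksom and Witt Nyström (2011), Theorem A).

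Let $\mathcal L$ be the class of plurisubharmonic $u$ on $\mathbb C^d$ such that $u-\frac12\log(1+|x|^2)$ extends to a real continuous function on $\mathbb P^d$. The **Robin function** of $u$ is $\rho_u(c):=\lim_{t\to\infty}\big(u(tc)-\log|t|\big)$. For $u,v\in\mathcal L$, define the energy
$$
\mathcal E(u,v):=\frac1{d+1}\sum_{j=0}^d\int(u-v)\,(dd^cu)^j\wedge(dd^cv)^{d-j},
$$
and define $\mathcal E_\infty(\rho_u,\rho_v)$ by the same formula on $\mathbb P^{d-1}$, with $d-1$ in place of $d$. Then
$$
\mathcal E_\infty(\rho_u,\rho_v)\le\int(\rho_u-\rho_v)\,(dd^c\rho_v)^{d-1},\tag{2.3}
$$
$$
(d+1)\,\mathcal E(u,v)-d\,\mathcal E_\infty(\rho_u,\rho_v)=\int u\,(dd^cu)^d-\int v\,(dd^cv)^d.\tag{2.4}
$$
See Berman and Boucksom (2010), Section 4. Identity (2.4) also follows by summing Theorem 5.5 of Bedford and Taylor (1988).

Call $W$ an **admissible sum of squares** of degree $j\ge1$ if $W=\sum_b|q_b|^2$ for finitely many $q_b\in\mathcal P_j$, where $W>0$ on $\mathbb C^d$ and $\widetilde W:=\sum_b|\widetilde q_b|^2>0$ on $\mathbb C^d\setminus\{0\}$. Every $u\in\mathcal L$ is a uniform limit of functions $(2j)^{-1}\log W$ of this kind.

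Now let $K\subset\mathbb R^d$ be a **convex body**, that is, a compact convex set with non-empty interior. For real $Q\in C(K)$, let $V_Q$ be the supremum of the plurisubharmonic functions that are at most $Q$ on $K$ and at most $\log(1+|x|)+O(1)$ everywhere. Then $V_Q\in\mathcal L$, and $(dd^cV_Q)^d$ is carried by $\{x\in K:V_Q(x)=Q(x)\}$. For these facts and the approximation property above, see Siciak (1981) and Section 1 of Berman, Boucksom and Witt Nyström (2011). The **equilibrium measure** is $\mu_K:=(dd^cV_0)^d$. By Theorem B of Berman and Boucksom (2010), the concave function $t\mapsto\mathcal E(V_{tQ},V_0)$ is differentiable, with
$$
\frac d{dt}\,\mathcal E(V_{tQ},V_0)=\int Q\,(dd^cV_{tQ})^d.\tag{2.5}
$$

## 3. Convex Bodies

Fix a convex body $K$. For $a\in\mathbb R^d$ and $c\in\mathbb C^d$, put
$$
E_{a,c}(\zeta):=a+c\,\zeta+\overline c/\zeta .
$$
Then $E_{a,c}(\mathbb T)$ is a real ellipse with center $a$, possibly degenerate. Define
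$$
B:=\{c\in\mathbb C^d:\ E_{a,c}(\mathbb T)\subseteq K\text{ for some }a\}.
$$
This set is compact, convex, invariant under multiplication by $\mathbb T$, and a neighborhood of $0$, so it is a ball. Put $\nu:=\nu_B$.

For $c\in\partial B$, choose a center $a(c)$ with $E_{a(c),c}(\mathbb T)\subseteq K$, as a Borel function on $\mathbb P^{d-1}$. Proposition 4.4 shows that the choice is unique for $\nu$-a.e. $c$. For a function $f$ on $K$, set
$$
f_c:=f\circ E_{a(c),c}\big|_{\mathbb T},\qquad
\sigma^2(f):=\int\sum_{k\ge1}k\,|\widehat{f_c}(k)|^2\,d\nu(c).
$$

A finite positive measure $\mu$ on $K$ is **Bernstein–Markov** if $\max_K|p|\le e^{o(k)}\|p\|_{L^2(\mu)}$ uniformly in $p\in\mathcal P_k$. By Markov's inequality, this holds if $\mu$ has a continuous positive density on $K$. In $L^2(\mu)$, let $P_k$ be the orthogonal projection onto $\mathcal P_k$, and let $\Pi_k$ be that onto $\mathcal V_k:=\mathcal P_k\ominus\mathcal P_{k-1}$. Functions act on $L^2(\mu)$ by multiplication.

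**Theorem 3.1.** *Let $K\subset\mathbb R^d$ be a convex body, and let $\mu$ have a continuous, strictly positive density on $K$. For every real $f\in C(K)$,*
$$
\lim_{n\to\infty}\frac1{r_n}\left[\log\frac{D_n(e^f\mu)}{D_{n-1}(e^f\mu)}-\log\frac{D_n(\mu)}{D_{n-1}(\mu)}\right]=\int f\,d\mu_K.\tag{3.1}
$$
*For every real $f\in C^1(\mathbb R^d)$,*
$$
\lim_{n\to\infty}\frac1{r_n}\left[\log\frac{D_n(e^f\mu)}{D_n(\mu)}-\operatorname{tr}(P_nf)\right]=\frac{\sigma^2(f)}2.\tag{3.2}
$$
*If $\mu$ is any Bernstein–Markov measure on $K$, then (3.1) and (3.2) hold along a set of $n$ of density 1.*

**Remark 3.2.** If $K=[-1,1]^d$, then $B$ is a polydisc, and a $\nu$-random ellipse is $t\mapsto(\cos(t+t_1),\dots,\cos(t+t_d))$ with independent uniform phases $t_j$. If $K$ is the Euclidean unit ball, it is the projection of a uniformly random great circle of the sphere $S^d$.

**Remark 3.3.** Some hypothesis on the shape of $K$ is to be expected. On a union of two intervals, the left side of (3.2) can oscillate (Pastur (2006)).

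**Remark 3.4.** We do not expand the linear term $\operatorname{tr}(P_nf)$ to order $r_n$. We also leave open whether the exceptional degrees disappear when the density is merely positive almost everywhere, as they do in one variable by Rakhmanov's theorem.

**Corollary 3.5.** *Let $\mu$ have a continuous positive density on $K$, and let $X_1,\dots,X_{N_n}$ be the determinantal point process given by $P_n$. For real $f\in C^1(\mathbb R^d)$, the random variable $r_n^{-1/2}\big(\sum_if(X_i)-\operatorname{tr}(P_nf)\big)$ tends in law to a centered normal variable of variance $\sigma^2(f)$.*

Since $x_j$ is self-adjoint and raises degrees by at most one, it maps $\mathcal V_k$ into $\mathcal V_{k-1}\oplus\mathcal V_k\oplus\mathcal V_{k+1}$. The results above rest on the following description of this recurrence, which is proved in Section 6.

**Theorem 3.6.** *Let $\mu$ be a Bernstein–Markov measure on $K$. There is a set $\mathcal N\subseteq\mathbb N$ of density 1, equal to $\mathbb N$ if $\mu$ has a continuous positive density, with the following property. For large $n\in\mathcal N$, one can choose*

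- *integers $m\sim r_n$ and $L_n\to\infty$,*
- *points $z_1,\dots,z_m\in\partial B$ whose empirical measures tend to $\nu$, and*
- *orthonormal vectors $e_{k,1},\dots,e_{k,m}\in\mathcal V_k$ for each $k\ge n-L_n$,*

*so that for all fixed $k\in\mathbb Z$ and $1\le j\le d$, as $n\to\infty$ in $\mathcal N$,*
$$
\frac1m\sum_{i=1}^m\big\|x_je_{n+k,i}-z_{ij}\,e_{n+k+1,i}-a_j(z_i)\,e_{n+k,i}-\overline{z_{ij}}\,e_{n+k-1,i}\big\|^2\to0.\tag{3.3}
$$

*Proof of Theorem 3.1.* We first take limits along $\mathcal N$. Let $f$ be a polynomial. Iterating (3.3) gives
$$
\frac1m\sum_i\Big\|fe_{n+k,i}-\sum_l\widehat{f_{z_i}}(l)\,e_{n+k+l,i}\Big\|^2\to0.
$$
The vectors $e_{n+k,i}$ span a subspace of $\mathcal V_{n+k}$ of codimension $o(r_n)$. By Proposition 4.4, the function $a$ is continuous $\nu$-a.e. and $\int\widehat{f_c}(0)\,d\nu=\int f\,d\mu_K$. Therefore
$$
\frac{\operatorname{tr}(\Pi_nf)}{r_n}\to\int f\,d\mu_K,\qquad
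\frac{\|\Pi_{n+k+l}f\Pi_{n+k}\|_{HS}^2}{r_n}\to\int|\widehat{f_c}(l)|^2\,d\nu(c).\tag{3.4}
$$
The first limit extends to $f\in C(K)$ by uniform approximation. Summing the second over $k\le0<k+l$ gives
$$
r_n^{-1}\|(I-P_n)fP_n\|^2_{HS}\to\sigma^2(f).\tag{3.5}
$$

Let $P_n(x,y)$ be the kernel of $P_n$. For real Lipschitz $f$,
$$
\begin{aligned}
\|(I-P_n)fP_n\|_{HS}^2&=\tfrac12\iint|f(x)-f(y)|^2|P_n(x,y)|^2\,d\mu\,d\mu\\
&\le\operatorname{Lip}(f)^2\sum_j\|\Pi_{n+1}x_j\Pi_n\|_{HS}^2
\le r_n\operatorname{Lip}(f)^2\max_K|x|^2.
\end{aligned}\tag{3.6}
$$
Also, $\sigma$ is a seminorm bounded by a multiple of $\operatorname{Lip}$. Hence (3.5) extends to $f\in C^1$ by polynomial approximation.

Put $\Lambda_n(t):=\log D_n(e^{tf}\mu)$, and mark the projections of $L^2(e^{tf}\mu)$ with a superscript $t$. Differentiation of the Gram determinant gives
$$
\Lambda_n'(t)=\operatorname{tr}(P_n^tf),\qquad\Lambda_n''(t)=\|(I-P_n^t)fP_n^t\|_{HS}^2.
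$$
Thus the brackets in (3.1) and (3.2) equal $\int_0^1\operatorname{tr}(\Pi_n^tf)\,dt$ and $\int_0^1(1-t)\Lambda_n''(t)\,dt$. After division by $r_n$, the integrands are uniformly bounded, the second by (3.6).

If $\mu$ has a continuous positive density, so does $e^{tf}\mu$. The result then follows from (3.4), (3.5) and bounded convergence. If $\mu$ is Bernstein–Markov, so is $e^{tf}\mu$. For each $t$, the absolute errors in (3.4) and (3.5) then tend to $0$ in Cesàro mean. So do their integrals over $t$, which gives convergence along a set of density 1. ∎

*Proof of Corollary 3.5.* By Andréief's identity, $\mathbf E\exp\big(t\sum_if(X_i)\big)=\exp\big(\Lambda_n(t)-\Lambda_n(0)\big)$. Now $\Lambda_n''(t)$ is the squared Hilbert–Schmidt norm of the map $p\mapsto fp$ from $\mathcal P_n$ to $L^2/\mathcal P_n$, and only the norms depend on $t$. Hence $\Lambda''_n(t)$ is within a factor $\exp(2|t|\max_K|f|)$ of $\Lambda_n''(0)$. With $t:=s/\sqrt{r_n}$, (3.5) gives $\Lambda_n(t)-\Lambda_n(0)-t\Lambda_n'(0)\to s^2\sigma^2(f)/2$ for every real $s$. ∎

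## 4. Inscribed Ellipses

We first describe $B^*$. For an affine function $\lambda$, write $\lambda'$ for its linear part. Put $J:=(d+1)(2d+1)$.

**Lemma 4.1.** *A linear form $\ell$ belongs to $B^*$ iff*
$$
\ell=-2\sum_{l=1}^J\omega_l\lambda_l'\tag{4.1}
$$
*for some $\omega_l\in\mathbb T$ and some real affine functions $\lambda_l$ that are non-negative on $K$ and have sum 1.*

*Proof.* Given (4.1), we have for all $a$ and $c$
$$
\sum_l\lambda_l\big(E_{a,c}(\omega_l)\big)=1-\operatorname{Re}\ell(c).\tag{4.2}
$$
Thus $\operatorname{Re}\ell\le1$ on $B$, and so $\ell\in B^*$.

Conversely, let $\mathcal C$ be the compact set of forms (4.1) that use only $d+1$ terms, and let $c\notin B$. The sets $K-E_{0,c}(\omega)$, $\omega\in\mathbb T$, have no common point. By Helly's theorem, the same is true for some $\omega_1,\dots,\omega_{d+1}$. Thus $K^{d+1}$ can be strictly separated from the affine space $\{(E_{a,c}(\omega_l))_l:a\in\mathbb R^d\}$. This gives real linear forms $\eta_l$, not all zero, with $\sum_l\eta_l=0$ and
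$$
\sum_l\eta_l\big(E_{0,c}(\omega_l)\big)<\sum_l\min_K\eta_l.
$$
The functions $\eta_l-\min_K\eta_l$ have a constant sum, which is positive because $K$ has interior. Dividing them by this sum yields $\ell\in\mathcal C$ with $\operatorname{Re}\ell(c)>1$.

Since $0\in\mathcal C$, the bipolar theorem shows that $B^*$ is the convex hull of $\mathcal C$. By Carathéodory's theorem, convex combinations of $2d+1$ elements suffice. ∎

Next we construct analogues of the Chebyshev polynomials. The generating function is suggested by the left inverses of extremal discs in Lempert (1981).

**Lemma 4.2.** *For $\ell\in B^*$ and $k\ge1$, there is $F_k\in\mathcal P_k$ with $\widetilde{F_k}=\ell^k$ and $\max_K|F_k|\le2J$.*

*Proof.* With the notation of (4.1), put
$$
\Phi_x(t):=\sum_l\lambda_l(x)\frac{1+\omega_lt}{1-\omega_lt}=1+2\sum_{j\ge1}t^j\sum_l\omega_l^j\lambda_l(x).
$$
Define $F_k$ by $\log\Phi_x(t)=-\sum_{k\ge1}F_k(x)t^k/k$. Each Taylor coefficient of $\Phi_x$ is affine in $x$, and that of $t$ has linear part $-\ell$. Hence $F_k\in\mathcal P_k$ and $\widetilde{F_k}=\ell^k$.

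For $x\in K$, the rational function $\Phi_x$ has degree at most $J$. Its real part is positive inside $\mathbb T$ and negative outside. So $\Phi_x(t)=\prod(1-\alpha t)/\prod(1-\beta t)$, with at most $J$ numbers $\alpha$ and at most $J$ numbers $\beta$, all on $\mathbb T$. Therefore $F_k(x)=\sum\alpha^k-\sum\beta^k$ has modulus at most $2J$. ∎

This recovers the known fact that
$$
\rho_{V_0}=0\quad\text{on }\partial B.\tag{4.3}
$$
Indeed, the maximum principle for $V_0(E_{a(c),c}(\zeta))-\log|\zeta|$ on $|\zeta|>1$ gives $\rho_{V_0}(c)\le0$. In the other direction, $V_0\ge k^{-1}\log|F_k/2J|$ for all $k$, so $\rho_{V_0}\ge\log|\ell|$ for every $\ell\in B^*$.

The following lemma will be used twice to recognize the equilibrium measure.

**Lemma 4.3.** *Let $\tau$ be a probability measure on $K$ such that*
$$
\int\log W\,d\tau\ge\int\log\widetilde W\,d\nu\tag{4.4}
$$
*for every admissible sum of squares $W$. Then $\tau=\mu_K$.*

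*Proof.* By uniform approximation, $\int u\,d\tau\ge\int\rho_u\,d\nu$ for all $u\in\mathcal L$. Fix a real $Q\in C(K)$, take $u:=V_{tQ}$, and put $G(t):=\mathcal E(V_{tQ},V_0)$. By (2.5), we have $\int u\,(dd^cu)^d=tG'(t)$. Using (4.3), (2.3) and (2.4), we obtain
$$
t\int Q\,d\tau\ge\int u\,d\tau\ge\int(\rho_u-\rho_{V_0})\,d\nu\ge\mathcal E_\infty(\rho_u,\rho_{V_0})=\frac{(d+1)G(t)-tG'(t)}d.
$$
A differentiable concave function is $C^1$, so the right side is $t\int Q\,d\mu_K+o(t)$ as $t\to0$. Since $t$ may have either sign, $\int Q\,d\tau=\int Q\,d\mu_K$. ∎

**Proposition 4.4.** *For $\nu$-a.e. $c$, there is only one $a$ with $E_{a,c}(\mathbb T)\subseteq K$, and the function $a(\cdot)$ is continuous at $c$. For $f\in C(K)$,*
$$
\int f\,d\mu_K=\int\widehat{f_c}(0)\,d\nu(c).\tag{4.5}
$$

Formulas of the type (4.5) appear, under additional hypotheses, in Burns, Levenberg and Ma'u (2009, 2015).

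*Proof.* For any Borel choice of centers, the right side of (4.5) defines a probability measure $\tau$ on $K$. If $q\in\mathcal P_j$, then $\zeta^{-j}q(E_{a,c}(\zeta))$ is holomorphic for $|\zeta|\ge1$ and has the value $\widetilde q(c)$ at infinity. Subharmonicity therefore gives (4.4), and so $\tau=\mu_K$.

In particular, $\int a_j(c)\,d\nu(c)$ does not depend on the choice of centers. Compare a Borel choice that maximizes $a_j(c)$ with one that minimizes it. They must agree in the $j$th coordinate $\nu$-a.e., which proves uniqueness. Finally, the set of pairs $(a,c)$ with $E_{a,c}(\mathbb T)\subseteq K$ is compact, so $a(\cdot)$ is continuous at every point of uniqueness. ∎

## 5. Quotients of Determinants

For the moment, let $B$ be any ball. Say that Hilbert norms $\|\cdot\|_k$ on the spaces $\mathcal H_k$ are **adapted** to $B$ if $\log(\|h\|_k/|h|_B)=o(k)$ uniformly in $h\ne0$. Let $g_k$ be the Gram determinant of the monomials of degree $k$. The $\ell^2$-norms on the Fekete points are adapted, and their Gram determinants are $\Delta_k^2$. Since $kr_k=O(N_k)$, it follows that for all adapted norms,
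$$
\log g_k=2\gamma_BN_k+o(N_k).\tag{5.1}
$$
Define
$$
\theta_k:=\frac1{2r_k}\log\frac{g_{k+1}}{g_k}-\gamma_B,\qquad\text{so that}\qquad\sum_{k<n}r_k\theta_k=o(N_n).\tag{5.2}
$$

Fix a **base degree** $n$, with Fekete points $z_1,\dots,z_m$, where $m=r_n$. For $k\ge n$, the evaluations at these points are linearly independent on $\mathcal H_k$, as one sees by multiplying the Lagrange polynomials by a power of a generic linear form. Apply the Gram–Schmidt process to the vectors that represent the evaluations. This gives orthonormal $e_{k,1},\dots,e_{k,m}\in\mathcal H_k$, where $e_{k,i}$ vanishes at $z_1,\dots,z_{i-1}$ and $\kappa_{k,i}:=e_{k,i}(z_i)>0$. If $h\in\mathcal H_k$ vanishes at $z_1,\dots,z_{i-1}$, then
$$
(h,e_{k,i'})=0\ \text{ for }i'<i,\qquad(h,e_{k,i})=h(z_i)/\kappa_{k,i}.\tag{5.3}
$$
Put $s_{k,i}:=\kappa_{k,i}/\kappa_{k+1,i}$. By (5.3), multiplication by any linear form $\ell$ is triangular, with diagonal entries
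$$
(\ell e_{k,i},e_{k+1,i})=s_{k,i}\,\ell(z_i).\tag{5.4}
$$

**Lemma 5.1.** *For adapted norms and fixed $j\ge0$, with base degree $n$ and $k:=n+j$,*
$$
\sum_{i=1}^m\log s_{k,i}\ge r_k\theta_k-o(r_n)\qquad(n\to\infty).
$$

The proof is in the appendix.

Now return to the ball $B$ of Section 3, and let $\mu$ be Bernstein–Markov on $K$. For $h\in\mathcal H_k$, let $\|h\|_k$ be the distance in $L^2(\mu)$ from $h$ to $\mathcal P_{k-1}$. The map $p\mapsto\widetilde p$ is an isometry of $\mathcal V_k$ onto $\mathcal H_k$, and we use it to regard $e_{k,i}$ as an element of $\mathcal V_k$. Gram's formula gives $g_k=D_k(\mu)/D_{k-1}(\mu)$.

These norms are adapted to $B$. Indeed, for $p\in\mathcal P_k$ and $c\in\partial B$, the number $\widetilde p(c)$ is the $k$th Fourier coefficient of $p_c$. Hence $|\widetilde p|_B\le\max_K|p|\le e^{o(k)}\|p\|$. Conversely, (2.1) and Lemma 4.2 give $\|h\|_k\le2J\mu(K)^{1/2}r_k|h|_B$. Multiplication by the polynomials of Lemma 4.2 also shows that
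$$
\|\ell^jh\|_{k+j}\le2J\,\|h\|_k\qquad(\ell\in B^*,\ h\in\mathcal H_k,\ j\ge0).\tag{5.5}
$$

Convexity bounds the numbers $s_{k,i}$ from above. Put $b_{k,i}:=\int x\,|e_{k,i}|^2\,d\mu\in K$.

**Lemma 5.2.** *Let $(\varphi_k)_{k\ge n}$ be non-negative and finitely supported, with $\sum\varphi_k^2=1$. Fix $i$, and put $b:=\sum\varphi_k^2b_{k,i}$ and $s:=\sum\varphi_k\varphi_{k+1}s_{k,i}$. Then $E_{b,sz_i}(\mathbb T)\subseteq K$, and consequently $s\le1$.*

*Proof.* For $\omega\in\mathbb T$, the vector $\psi:=\sum_k\varphi_k\omega^{-k}e_{k,i}$ has norm 1. By (5.4) and the three-term recurrence,
$$
\int x\,|\psi|^2\,d\mu=E_{b,sz_i}(\omega).\tag{5.6}
$$
This barycenter lies in $K$. Thus $sz_i\in B$, whereas $z_i\in\partial B$. ∎

In particular, $s_{k,i}\le2$. A bound from below comes from the following inequality of Bernstein type. It is proved by a Rellich identity, and it is essential that the coefficient of $k$ is exactly 1.

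**Lemma 5.3.** *Suppose that $\mu$ has a positive density $w\in C^1(K)$. There is $C$ such that for all $k\ge1$, $h\in\mathcal H_k$ and $c\in B$,*
$$
\|\partial_ch\|_{k-1}\le(k+C)\|h\|_k,\qquad\text{where }\partial_c:=\textstyle\sum_jc_j\,\partial/\partial x_j.
$$

*Proof.* Choose $a$ with $E_{a,c}(\mathbb T)\subseteq K$. Let $\eta$ be the outer unit normal at $x\in\partial K$, and let $dS$ be surface measure. Since $\eta\cdot E_{a,c}(\omega)\le\eta\cdot x$ for all $\omega\in\mathbb T$, we have
$$
2|c\cdot\eta|\le(x-a)\cdot\eta.\tag{5.7}
$$
Let $p\in\mathcal V_k$ and $q\in\mathcal V_{k-1}$ be unit vectors. The polynomial $(x-a)\cdot\nabla p-kp$ lies in $\mathcal P_{k-1}$, so it is orthogonal to $p$. The divergence theorem therefore gives
$$
\int_{\partial K}|p|^2\,(x-a)\cdot\eta\;w\,dS=2k+O(1).
$$
The same estimate holds for $q$. Since $p$ is orthogonal to all derivatives of $q$, the divergence theorem also gives
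$$
\int_{\partial K}p\,\overline q\;c\cdot\eta\;w\,dS=(\partial_cp,q)+O(1).
$$
By (5.7) and the Cauchy–Schwarz inequality, $|(\partial_cp,q)|\le k+O(1)$. The constants depend only on $K$ and $w$. Finally, $\Pi_{k-1}\partial_cp$ has leading part $\partial_c\widetilde p$. ∎

**Proposition 5.4.** *If $\mu$ has a continuous positive density, then $\liminf_{k\to\infty}\theta_k\ge0$. If $\mu$ is Bernstein–Markov, then there is a set of $n$ of density 1 along which $\theta_{n+k}\to0$ for every $k\in\mathbb Z$.*

*Proof.* Changing the logarithm of the density by at most $\epsilon$ changes $\log g_k$ by at most $\epsilon r_k$. For the first assertion we may therefore assume that Lemma 5.3 applies.

Identify a functional $y\in\mathcal H_k^*$ with the homogeneous polynomial $\ell\mapsto y(\ell^k)$ on the dual of $\mathbb C^d$. The dual norms $\|\cdot\|_k^*$ are adapted to $B^*$: Lemma 4.2 gives $|y|_{B^*}=O(\|y\|_k^*)$, and (2.1) gives $\|y\|_k^*\le e^{o(k)}|y|_{B^*}$. Mark the quantities belonging to these norms with a star.

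Multiplication by the linear function $\ell\mapsto\ell(c)$ is the transpose of $\partial_c/(k+1):\mathcal H_{k+1}\to\mathcal H_k$. For $c\in B$, it therefore has norm at most $1+C/(k+1)$. Each point of $\partial B^*$ takes the value 1 at some $c\in B$, so (5.4) gives $s^*_{k,i}\le1+C/(k+1)$. By Lemma 5.1, $\limsup\theta_k^*\le0$.

It remains to see that $\theta_k+\theta_k^*\to0$. We have $g_kg_k^*=\pi_k^2$, where $\pi_k:=\prod_{|\alpha|=k}(\alpha!/k!)$. Pairing $\alpha$ with $\alpha+(1,0,\dots,0)$ gives
$$
\log\frac{\pi_{k+1}}{\pi_k}=\sum_{|\alpha|=k}\log\frac{\alpha_1+1}{k+1}+\sum_{|\alpha|=k+1,\ \alpha_1=0}\log\frac{\alpha!}{(k+1)!}.
$$
Divide by $r_k$. The first sum becomes a Riemann sum for the integrable function $\log t_1$ on a simplex. By Stirling's formula, the second becomes a constant times a Riemann sum for $\sum t_j\log t_j$ on a face, up to $o(1)$. Thus $\theta_k+\theta_k^*$ converges, and its limit is $0$ by (5.2).

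For the second assertion we use an argument of Simon (2009). Apply Lemma 5.2 with $\varphi$ constant on $\{n,\dots,n+L-1\}$, and average over $i$. Lemma 5.1 and the inequality between arithmetic and geometric means give
$$
\limsup_{n\to\infty}\sum_{k=n}^{n+L-2}e^{\theta_k}\le L.
$$
As $L$ is arbitrary, $\sum_{k<n}r_ke^{\theta_k}\le(1+o(1))N_n$. By (5.2), it follows that $\sum_{k<n}r_k(e^{\theta_k}-1-\theta_k)=o(N_n)$. Hence $\{k:|\theta_k|>\epsilon\}$ has density $0$ for every $\epsilon>0$. A diagonal argument finishes the proof. ∎

## 6. Recurrence Coefficients

*Proof of Theorem 3.6.* Take $\mathcal N$ from Proposition 5.4, so that $\liminf_{n\in\mathcal N}\theta_{n+k}\ge0$ for every $k\in\mathbb Z$. Apply Lemma 5.1 with base degree $n-L$ for each fixed $L$. A diagonal argument gives $L_n\to\infty$, with $L_n=o(n)$, such that for base degree $n-L_n$,
$$
\liminf_{n\in\mathcal N}\frac1m\sum_i\log s_{n+k,i}\ge0\qquad(k\in\mathbb Z).\tag{6.1}
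$$
We use the points and vectors given by this base degree.

From now on we suppress $n$ and $i$. Thus $e_k$, $s_k$, $b_k$, $z$ and $a$ stand for $e_{n+k,i}$, $s_{n+k,i}$, $b_{n+k,i}$, $z_i$ and $a(z_i)$. Write $\mathbf E$ for the average over $i$. For scalars or vectors $y$ depending on $n$ and $i$, put
$$
[\![y]\!]:=\limsup_n\big(\mathbf E\|y\|^2\big)^{1/2},
$$
and write $y\approx y'$ if $[\![y-y']\!]=0$. This relation is preserved by uniformly bounded operators, which may depend on $i$.

By passing to subsequences, we may assume that for every $k$, the measures $\mathbf E|e_k|^2\mu$ have a weak limit $\tau_k$, and that the sum over $j$ of the left side of (3.3) has a limit $\epsilon_k$. We must show that $\epsilon_k=0$.

For an affine function $\lambda$, write $\lambda^+$, $\lambda^0$ and $\lambda^-$ for the parts of multiplication by $\lambda$ that raise, preserve and lower the index of the spaces $\mathcal V_k$.

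*Step 1: the diagonal entries.* We claim that
$$
s_k\approx1\qquad(k\in\mathbb Z).\tag{6.2}
$$
We use the trial functions $\varphi_k:=(1-|k|/L)^+$, as in Damanik, Hundertmark, Killip and Simon (2003). They satisfy $\sum\varphi_k^2-\sum\varphi_k\varphi_{k+1}=1/L$. Lemma 5.2 therefore gives
$$
\sum_k\varphi_k\varphi_{k+1}(\mathbf Es_k-1)\le1/L.
$$
By (6.1), every term on the left has non-negative lower limit. Hence each has upper limit at most $1/L$. Letting $L\to\infty$, we get $\mathbf Es_k\to1$. Then $\mathbf E(s_k-1-\log s_k)\to0$ by (6.1). Since $0<s_k\le2$, this proves (6.2).

*Step 2: one linear form acts as a shift.* For each $i$, choose $\ell\in B^*$ with $\ell(z)=1$, and represent it as in (4.1). With the same $\varphi$, put $\psi_l:=\sum_k\varphi_k\omega_l^{-k}e_k$. Since $0\le\lambda_l\le1$ on $K$, (5.6) and (4.2) give
$$
\sum_l\|\lambda_l\psi_l\|^2\le\sum_l\int\lambda_l|\psi_l|^2\,d\mu=\sum_k\varphi_k^2-\sum_k\varphi_k\varphi_{k+1}s_k\approx1/L.
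$$
Project $\lambda_l\psi_l$ onto $\mathcal V_{n+k}$ and let $L\to\infty$. We obtain
$$
\omega_l\lambda_l^+e_{k-1}+\lambda_l^0e_k+\overline{\omega_l}\,\lambda_l^-e_{k+1}\approx0\qquad(k\in\mathbb Z,\ l\le J).\tag{6.3}
$$
Summing over $l$ and using (6.2) gives
$$
\big(\ell^+e_{k-1}-s_{k-1}e_k\big)+\big((\ell^+)^*e_{k+1}-s_ke_k\big)\approx0.
$$
By (5.3) and (5.4), the second summand lies in the span of the vectors $e_{n+k,i'}$ with $i'<i$, while the first is orthogonal to that span. Therefore
$$
\ell^+e_k\approx e_{k+1}\qquad(k\in\mathbb Z).\tag{6.4}
$$

*Step 3: the average density.* We claim that
$$
\overline\tau_L:=\frac1L\sum_{k=-L}^{-1}\tau_k\to\mu_K\quad\text{weakly as }L\to\infty.\tag{6.5}
$$
Let $W=\sum_b|q_b|^2$ be an admissible sum of squares of degree $j$. Let $R$ be the orthogonal projection onto the span of the $e_{n+k,i}$ with $-L\le k<0$ and $i\le m$. Then $\det(RWR)$, taken on this span, is the Gram determinant of the vectors $(q_be_{n+k,i})_b$ in $\bigoplus_bL^2(\mu)$.

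Take inner products of these vectors with the orthonormal vectors
$$
\widetilde W(z_{i'})^{-1/2}\big(\widetilde q_b(z_{i'})\,e_{n+k'+j,\,i'}\big)_b\qquad(-L\le k'<0,\ i'\le m).
$$
An inner product vanishes if $k'>k$. By (5.3), it also vanishes if $k'=k$ and $i'<i$. So the matrix of inner products is triangular, and its diagonal entries are $\widetilde W(z)^{1/2}s_k\cdots s_{k+j-1}$. Since projection does not increase a Gram determinant, (6.1) gives
$$
\liminf_n\frac{\log\det(RWR)}{Lm}\ge\int\log\widetilde W\,d\nu.
$$

On $\mathbb R^d$, the function $W$ is a real polynomial, so it changes the index of $\mathcal V_k$ by at most $2j$. Also, $R$ differs from $\sum_{k=-L}^{-1}\Pi_{n+k}$ by a projection of rank $o(m)$. Hence $RW-WR$ has rank at most $Cm$ for large $n$, with $C$ independent of $L$. For each integer $p\ge1$, the operator $(RWR)^p-RW^pR$ then has rank at most $pCm$ and norm at most $2\max_KW^p$. Approximating the logarithm by polynomials on $[\min_KW,\max_KW]$, we get
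$$
\lim_{L\to\infty}\limsup_n\frac{|\log\det(RWR)-\operatorname{tr}(R\log W)|}{Lm}=0.
$$
Since $\operatorname{tr}(R\log W)/(Lm)\to\int\log W\,d\overline\tau_L$, every limit point of $\overline\tau_L$ satisfies (4.4). Lemma 4.3 now proves (6.5).

*Step 4: most $\epsilon_k$ are small.* Expand the square in (3.3), and use (5.4), (6.2) and the a.e. continuity of $a(\cdot)$. This gives
$$
\epsilon_k=\int|x|^2\,d\tau_k-\int\big(|a(c)|^2+2|c|^2\big)\,d\nu(c)-2\lim_n\mathbf E\,a\cdot(b_k-a).
$$
By (4.5), the second integral equals $\int|x|^2\,d\mu_K$. By (6.5), the difference of the two integrals therefore tends to $0$ when averaged over $-L\le k<0$, as $L\to\infty$.

To treat the last term, put $b:=L^{-1}\sum_{k=-L}^{-1}b_k$. By Lemma 5.2 and (6.2), we have $E_{b,sz}(\mathbb T)\subseteq K$ with $s\approx1-1/L$. For $L\ge3$, let $\delta_L(c)$ be the diameter of
$$
\{a'\in\mathbb R^d:\ E_{a',(1-2/L)c}(\mathbb T)\subseteq K\}.
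$$
For all but $o(m)$ indices $i$, this set for $c=z$ contains both $a$ and $b$. The function $\delta_L$ is upper semicontinuous, so $\limsup_n\mathbf E|b-a|\le\int\delta_L\,d\nu$. By Proposition 4.4, $\delta_L\downarrow0$ $\nu$-a.e. We conclude that $L^{-1}\sum_{k=-L}^{-1}\epsilon_k\to0$, whence
$$
\liminf_{k\to-\infty}\epsilon_k=0.\tag{6.6}
$$

*Step 5: all $\epsilon_k$ vanish.* Fix $j$, and put
$$
u_k:=x_j^+e_k-z_je_{k+1},\qquad v_k:=x_j^0e_k-a_je_k,
$$
where $z_j$ now denotes the $j$th coordinate of $z$. Both $[\![u_k]\!]$ and $[\![v_k]\!]$ are at most $\epsilon_k^{1/2}$.

The operators $x_j^+$ and $\ell^+$ commute, so (6.4) gives $u_{k+1}\approx\ell^+u_k$. By (5.5), all powers of $\ell^+$ have norm at most $2J$. Hence $[\![u_k]\!]\le2J[\![u_{k'}]\!]$ whenever $k'<k$. By (6.6), $u_k\approx0$ for all $k$.

Next, $x_j^-$ is the adjoint of $x_j^+$. Comparison of Hilbert–Schmidt norms gives
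$$
\mathbf E\|x_j^-e_k\|^2=\mathbf E\|x_j^+e_{k-1}\|^2+o(1)=\mathbf E|z_j|^2+o(1).
$$
Since $(x_j^-e_k,e_{k-1})=s_{k-1}\overline{z_j}$, it follows that $x_j^-e_k\approx\overline{z_j}\,e_{k-1}$.

It remains to treat $v_k$. The terms of (4.2) for $c=z$ are non-negative and have sum $0$, so $\lambda_l(E_{a,z}(\omega_l))=0$ for every $l$. Insert into (6.3) what we have just proved about the raising and lowering parts. This gives $\lambda_l^0e_k\approx\lambda_l(a)e_k$, and therefore $\ell^0e_k\approx\ell(a)e_k$.

Now compare the parts of $x_j\ell=\ell x_j$ that raise the index by one:
$$
x_j^+\ell^0+x_j^0\ell^+=\ell^+x_j^0+\ell^0x_j^+.
$$
Apply both sides to $e_k$. The first and last terms are both $\approx z_j\ell(a)e_{k+1}$. So $x_j^0e_{k+1}\approx\ell^+x_j^0e_k$, that is, $v_{k+1}\approx\ell^+v_k$. As before, (5.5) and (6.6) give $v_k\approx0$ for all $k$. All three components of the vector in (3.3) are thus $\approx0$, and so $\epsilon_k=0$. ∎

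## 7. Appendix

The argument below is a form, at a single degree, of the reduction to a hyperplane in Rumely's (2007) formula for the transfinite diameter.

*Proof of Lemma 5.1.* We first choose an auxiliary linear form. Let $\ell$ range over the forms of Euclidean norm 1, with the uniform measure. Let $\nu_n$ be the empirical measure of the Fekete points of degree $n$, and put
$$
U_n(\ell):=\int\log|\ell|\,d\nu_n,\qquad U(\ell):=\int\log|\ell|\,d\nu_B.
$$
Upper semicontinuity gives $\limsup_n U_n\le U$ everywhere. Also $U_n\to U$ in $L^1(d\ell)$, because $z\mapsto\log|\ell(z)|$ is a continuous map from $\partial B$ to $L^1(d\ell)$.

A unitary change of coordinates alters neither $g_k$ nor $\Delta_k$. So for any given $\ell$, we may take $\ell=x_1$. Let $\Delta_k'$ and $\gamma(\ell)$ be the quantities in (2.2) for the ball $B\cap\ker\ell$. In $d-1$ variables, $r_k$ plays the role of $N_k$, so $\log\Delta_k'=r_k\gamma(\ell)+o(r_k)$.

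Adjoin the Fekete points of degree $k+1$ for $B\cap\ker\ell$ to those of degree $k$ for $B$. The resulting matrix of degree $k+1$ is block triangular, whence
$$
\log\Delta_{k+1}\ge\log\Delta_k+r_kU_k(\ell)+\log\Delta'_{k+1}.
$$
Sum over $k<n$ and divide by $N_n$. The weighted averages of the $U_k$ tend to $U$ a.e. along a subsequence, so
$$
\gamma_B\ge U(\ell)+\gamma(\ell)>-\infty\quad\text{for a.e. }\ell.\tag{7.1}
$$
Next, the set of $\ell$ with $|\ell(z)|<n^{-d}$ at some Fekete point $z$ of degree $n$ has measure $O(r_nn^{-2d})$. By the Borel–Cantelli lemma, we may fix $\ell$ that satisfies (7.1) and also $\min_i|\ell(z_i)|\ge n^{-d}$ for all large $n$.

Let $h_i\in\mathcal H_n$ be the Lagrange polynomials, and let $k=n+j$. Let $I_k\subset\mathcal H_k$ consist of the polynomials that vanish at all $z_i$. Its dimension is $r_k-r_n=O(n^{d-2})$. The polynomials $\ell^jh_i/\ell(z_i)^j$ are dual to the evaluations at the $z_i$. Hence their projections onto $I_k^\perp$ have Gram determinant $\prod_i\kappa_{k,i}^{-2}$.

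Consider the projection of $\ell^j\mathcal H_n$ onto $I_k^\perp$. All but at most $\dim I_k$ of its singular values equal 1. The others lie between $e^{-o(n)}$ and $1$, because its inverse is
$$
h\mapsto\sum_ih(z_i)\,\ell^jh_i/\ell(z_i)^j,
$$
which has norm at most $e^{o(n)}$ for adapted norms. Thus, if $\Gamma_k$ is the Gram determinant of the polynomials $\ell^jh_i$, then
$$
\sum_i\log\kappa_{k,i}=j\,r_nU_n(\ell)-\tfrac12\log\Gamma_k+o(r_n).
$$
Subtracting the same equation for $j+1$, we get
$$
\sum_i\log s_{k,i}=\tfrac12\log(\Gamma_{k+1}/\Gamma_k)-r_nU_n(\ell)+o(r_n).\tag{7.2}
$$

Let $M:\mathcal H_k\to\mathcal H_{k+1}$ be multiplication by $\ell$. Then $\Gamma_{k+1}/\Gamma_k$ is the determinant of the compression of $M^*M$ to $\ell^j\mathcal H_n$. This subspace has codimension $O(n^{d-2})$, and $\|M\|\le e^{o(n)}$. By Fischer's inequality,
$$
\log(\Gamma_{k+1}/\Gamma_k)\ge\log\det(M^*M)-o(r_n).\tag{7.3}
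$$

Finally, Gram's formula gives $\det(M^*M)=g_{k+1}/(g_kg'_{k+1})$. Here $g'_{k+1}$ is the Gram determinant of the monomials in $x_2,\dots,x_d$ for the quotient norm on $\mathcal H_{k+1}/\ell\mathcal H_k$. These quotient norms are adapted to $B\cap\ker\ell$. Indeed, restriction to $\ker\ell$ does not increase the maximum norm, while (2.1) and the Hahn–Banach theorem show that each homogeneous polynomial on $\ker\ell$ extends with a loss of at most a factor $r_{k+1}$. By (5.1),
$$
\log g'_{k+1}=2r_k\gamma(\ell)+o(r_k).
$$
Combining this with (7.2), (7.3) and (7.1), we obtain
$$
\sum_i\log s_{k,i}\ge\tfrac12\log\frac{g_{k+1}}{g_k}-r_k\big(\gamma(\ell)+U(\ell)\big)-o(r_n)\ge r_k\theta_k-o(r_n).\qquad∎
$$
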